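\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
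\numberwithin{equation}{section}

\begin{document}

\title[Unique decomposition for products of ultrapowers]
{Unique decomposition for tensor and free products of ultrapowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Ultrapower, type $\mathrm{II}_1$ factor, unique prime
factorization, free product, graph product}
\subjclass[2020]{Primary 46L10; Secondary 46L54, 46M07}

\begin{abstract}
We prove that a type $\mathrm{II}_1$ ultraproduct of finite factors,
embedded in any graph product of tracial von Neumann algebras,
intertwines into one of the vertex algebras. We deduce that a graph
product of such ultraproducts determines the graph, and determines
the vertex algebras up to amplification. No condition is imposed on
the graph or on the factors entering the ultraproducts. In
particular, free products of ultrapowers decompose uniquely, and
tensor products of ultrapowers decompose uniquely up to
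amplification. This settles Problems~49 and~50 in the list of
Kunnawalkam Elayavalli.
\end{abstract}
\maketitle

\section{Introduction}

Ultrapowers of type $\mathrm{II}_1$ factors have long been known to
resist decomposition. Popa \cite{Po83} showed that the ultrapower of
the hyperfinite type $\mathrm{II}_1$ factor $\cR$ has no Cartan
subalgebra, and Fang, Ge, and Li \cite{FGL06} showed that ultrapowers
are prime. One may therefore ask whether an algebra assembled from
ultrapowers determines its pieces. Kunnawalkam Elayavalli
\cite[Problems~49 and~50]{KE25} poses two questions of this kind for
separable type $\mathrm{II}_1$ factors $\cN_i$, $\cP_j$ and a free
ultrafilter $\omega$ on $\NN$. The first asks whether an isomorphism
\[
 \cN_1^\omega\vt\cN_2^\omega\cong\cP_1^\omega\vt\cP_2^\omega
\]
forces the $\cN_i$ to be elementarily equivalent to the $\cP_i$,
after a permutation. The second asks whether, for finite sets $I$
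and $J$, an isomorphism
\[
 \ast_{i\in I}\,\cN_i^\omega\cong\ast_{j\in J}\,\cP_j^\omega
\]
forces $|I|=|J|$ and the same conclusion about the factors. Here two
factors are \emph{elementarily equivalent} if they have isomorphic
ultrapowers with respect to some ultrafilters.

Ozawa and Popa \cite{OP04} proved the first unique prime
factorization theorem for type $\mathrm{II}_1$ factors. Uniqueness
of free product decompositions was established by Ozawa \cite{Oz06},
and subsequently in other settings by Ioana, Peterson, and Popa
\cite{IPP08}, Chifan and Houdayer \cite{CH10}, and Houdayer and Ueda
\cite{HU16}. Borst, Caspers, and Chen \cite{BCC24} treated graph
products over a class of rigid graphs. All these theorems require
some structure in the individual factors, such as an
Akemann--Ostrand condition, relative property~(T), a tensor
splitting, or property Gamma. In the two problems above, the factors
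$\cN_i$ and $\cP_j$ are arbitrary.

We treat both problems through the graph products of M{\l}otkowski
\cite{Ml04} and Caspers and Fima \cite{CF17}. Given a graph $\Gamma$
and tracial von Neumann algebras $(\cM_v)_{v\in\Gamma}$, the
\emph{graph product} $\cM_\Gamma$ is generated by the $\cM_v$, with
algebras at adjacent vertices commuting and algebras at distinct
nonadjacent vertices free. Complete graphs give tensor products, and
graphs without edges give free products. We write $\lk(v)$ for the
subgraph induced on the neighbors of $v$.

In what follows, graphs are simple and may have any cardinality, and
von Neumann algebras need not be separable. By an
\emph{ultraproduct factor} we mean a type $\mathrm{II}_1$ factor
isomorphic to a tracial ultraproduct of finite factors along some
free ultrafilter on $\NN$. This class contains the ultrapowers of
all type $\mathrm{II}_1$ factors, as well as the matrix
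ultraproducts. Our first theorem locates the ultraproduct factors
inside an arbitrary graph product. It is stated in terms of Popa's
intertwining relation $\prec$, which is recalled in
Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:vertex}
Let $\cM=\cM_\Gamma$ be a graph product of tracial von Neumann
algebras, and let $p\in\cM$ be a nonzero projection. If a von
Neumann subalgebra $\cN\subseteq p\cM p$ is an ultraproduct factor,
then $\cN\prec_{\cM}\cM_v$ for some $v\in\Gamma$.
\end{theorem}

The proof uses the fact that a sequence of independent symmetries in
an ultraproduct factor is unitarily conjugate to each of its
subsequences. Conjugacy of abelian subalgebras was exploited in
\cite{Po83}. Its use through sequences of symmetries, in the study
of embeddings of ultraproducts, appears in the work of Ma
\cite[Proposition~2.3]{Ma26} on group von Neumann algebras. The
additional ingredient here is an estimate in the Fock space of a
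graph product (Lemma~\ref{lem:position}). When intertwining fails,
it produces elements of $\cN$ that are almost orthogonal to
\emph{all} elementary tensors of a given length.

When the vertex algebras are themselves ultraproduct factors,
Theorem~\ref{thm:vertex} leads to the following rigidity result. We
write $\cP^t$ for the amplification of $\cP$ by $t>0$.

\begin{theorem}\label{thm:rigidity}
Let $(\cN_v)_{v\in\Gamma}$ and $(\cP_w)_{w\in\Lambda}$ be
ultraproduct factors indexed by nonempty graphs, and let
$\theta\colon\cN_\Gamma\to\cP_\Lambda$ be a $^*$-isomorphism. Then
there is a graph isomorphism $\alpha\colon\Gamma\to\Lambda$ with the
following properties.
\begin{enumerate}[label=$(\arabic*)$, leftmargin=*]
 \item If $v$ is an isolated vertex, then $\theta(\cN_v)$ is
 unitarily conjugate to $\cP_{\alpha(v)}$ in $\cP_\Lambda$.
 \item If $v$ is not isolated, then there is $t_v>0$ such that
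 \[
  \cN_v\cong(\cP_{\alpha(v)})^{t_v},\qquad
  \cN_{\lk(v)}\cong(\cP_{\lk(\alpha(v))})^{1/t_v}.
 \]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:rigidity} gives a positive answer to
\cite[Problem~50]{KE25}, for index sets of any cardinality and with
isomorphism of the ultrapowers in the conclusion; see
Corollary~\ref{cor:free}. It also classifies finite tensor products
of ultrapowers, and shows that \cite[Problem~49]{KE25} has a positive
answer up to amplification; see Corollary~\ref{cor:tensor}. By a
theorem of Ando and Goldbring \cite{AG26}, the amplifications cannot
be omitted, so the literal form of Problem~49 has a negative answer;
see Remark~\ref{rem:amplification}. The results apply in particular
to the ultrapowers of $\cR$ and $L(\mathbb F_\infty)$, although
$\cR\vt\cR\cong\cR$ and
$L(\mathbb F_\infty)\ast L(\mathbb F_\infty)\cong L(\mathbb F_\infty)$.

Section~\ref{sec:prelim} collects the required facts on
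ultraproducts, intertwining, and graph products. In
Section~\ref{sec:vertex}, we establish the Fock space estimate and
prove Theorem~\ref{thm:vertex}. In Section~\ref{sec:rigidity}, we
prove Theorem~\ref{thm:rigidity} and apply it to the two problems.

\section{Preliminaries}\label{sec:prelim}

For a tracial von Neumann algebra $(\cM,\tau)$, we write
$\langle x,y\rangle=\tau(y^*x)$, $\|x\|_r=\tau(|x|^r)^{1/r}$,
$x^\circ=x-\tau(x)1$, and $\cM^\circ=\cM\cap\ker\tau$. The
trace-preserving conditional expectation onto a von Neumann
subalgebra $\cB$ is denoted by $E_{\cB}$. A subalgebra of a corner
$p\cM p$ is understood to have unit $p$. Its norms are computed with
the trace of $\cM$.

Projections and unitary operators in a tracial ultraproduct have
representatives of the same kind. Hence nonzero corners of
ultraproduct factors are ultraproduct factors. The same is true of
matrix algebras over them, and therefore of all their
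amplifications. In particular, $(\cN^\omega)^t\cong(\cN^t)^\omega$
for every type $\mathrm{II}_1$ factor $\cN$.

A \emph{Rademacher sequence} in a type $\mathrm{II}_1$ factor is a
sequence $(s_j)_{j\geqslant1}$ of commuting self-adjoint unitary
operators such that $\tau(s_{j_1}\cdots s_{j_k})=0$ whenever
$k\geqslant1$ and $j_1<\cdots<j_k$. The following lemma is a case of
the well-known conjugacy of separable amenable subalgebras of
ultraproducts; see \cite[Section~2]{Po14}.

\begin{lemma}\label{lem:conjugacy}
Let $(s_j)$ and $(t_j)$ be Rademacher sequences in an ultraproduct
factor $\cN$. Then there is a unitary $u\in\cN$ such that
$us_ju^*=t_j$ for every $j\geqslant1$.
\end{lemma}

\begin{proof}
Write $\cN=\prod_\omega\cN_n$, $s_j=(s_{j,n})_\omega$, and
$t_j=(t_{j,n})_\omega$. The minimal projections of
$W^*(s_1,\ldots,s_k)$ and of $W^*(t_1,\ldots,t_k)$ all have trace
$2^{-k}$. Since $\cN$ is a factor, some unitary $u_k$ satisfies
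$u_ks_ju_k^*=t_j$ for $j\leqslant k$. Choose unitary representatives
$u_k=(u_{k,n})_\omega$. The set
\[
 S_k=\Bigl\{n\geqslant k:\max_{j\leqslant k}
 \|u_{k,n}s_{j,n}u_{k,n}^*-t_{j,n}\|_2<\frac1k\Bigr\}
\]
belongs to $\omega$. Let $k(n)$ be the largest $k$ with $n\in S_k$,
and put $k(n)=1$ if there is no such $k$. Then $k(n)\to\infty$ along
$\omega$, and $u=(u_{k(n),n})_\omega$ has the required property.
\end{proof}

Let $\cQ\subseteq p\cM p$ and $\cB\subseteq\cM$ be von Neumann
subalgebras. We write $\cQ\prec_{\cM}\cB$ if there are projections
$e\in\cQ$ and $f\in\cB$, a unital normal $^*$-homomorphism
$\varphi\colon e\cQ e\to f\cB f$, and a nonzero partial isometry
$a\in e\cM f$ such that
\[
 xa=a\varphi(x)\qquad(x\in e\cQ e).
\]
In this situation, $aa^*$ commutes with $e\cQ e$, and $a^*a$
commutes with $\varphi(e\cQ e)$. We use Popa's intertwining theorem
in the following form.

\begin{lemma}\label{lem:popa}
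Let $\cQ\subseteq p\cM p$ and $\cB_1,\ldots,\cB_k\subseteq\cM$ be
von Neumann subalgebras. Then $\cQ\not\prec_{\cM}\cB_i$ for all $i$
if and only if, for every finite set $F\subseteq\cM$ and every
$\delta>0$, there is a unitary $u\in\cQ$ such that
\[
 \|E_{\cB_i}(xuy)\|_2<\delta\qquad(x,y\in F,\ 1\leqslant i\leqslant k).
\]
\end{lemma}

\begin{proof}
The case $k=1$ is \cite[Theorem~2.1 and Corollary~2.3]{Po06}; see
\cite[Theorem~2.3]{HV13} for a version without separability
assumptions. For general $k$, apply this case inside
$\cM\oplus\cdots\oplus\cM$ to the diagonal copy of $\cQ$ and the
subalgebra $\cB_1\oplus\cdots\oplus\cB_k$.
\end{proof}

We next recall the structure of graph products from \cite{CF17}. Let
$W$ be the right-angled Coxeter group of a graph $\Gamma$. It is
generated by the vertices, which have order two and commute when
they are adjacent. Write $|g|$ for the word length of $g\in W$. A
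word $(v_1,\ldots,v_k)$ is \emph{reduced} if any two occurrences of
a vertex $v$ are separated by a vertex outside $\{v\}\cup\lk(v)$.
The reduced words are exactly the shortest expressions of elements
of $W$. Two of them represent the same element if and only if they
differ by interchanges of consecutive letters that are adjacent in
$\Gamma$.

A \emph{reduced product} of length $k$ is an operator
$y=y_1\cdots y_k$, where $(v_1,\ldots,v_k)$ is reduced and
$y_r\in\cM_{v_r}^\circ$. We call the $y_r$ its \emph{letters} and
the $v_r$ its \emph{vertices}. Scalars count as reduced products of
length zero. The graph product $\cM_\Gamma$ is the tracial von
Neumann algebra generated by trace-preserving copies of the $\cM_v$,
in which algebras at adjacent vertices commute and all reduced
products of positive length have trace zero. One has an orthogonal
decomposition
\begin{equation}\label{eq:fock}
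 L^2(\cM_\Gamma)=\bigoplus_{g\in W}\cH_g,\qquad
 \cH_g\cong\bigotimes_{r=1}^k\bigl(L^2(\cM_{v_r})\ominus\CC1\bigr),
\end{equation}
where $(v_1,\ldots,v_k)$ is any reduced word for $g$, and the
unitary identification sends $y_1\cdots y_k$ to
$y_1\otimes\cdots\otimes y_k$. The vertex algebras of an induced
subgraph generate the graph product over that subgraph, with
$\cM_\emptyset=\CC1$. Moreover,
$\cM_v\vee\cM_{\lk(v)}=\cM_v\vt\cM_{\lk(v)}$.

By a \emph{monomial of degree $\ell$} we mean a product of $\ell$
contractions, each belonging to some vertex algebra.

\begin{lemma}\label{lem:monomial}
A monomial of degree $\ell$ is a sum of at most $2^\ell$ reduced
products, each of length at most $\ell$ and $2$-norm at most $1$.
\end{lemma}

\begin{proof}
Let $y\in\cH_g$ be a reduced product, and let $x\in\cM_v$ be a
contraction. If $|vg|>|g|$, then $xy=x^\circ y+\tau(x)y$. Otherwise,
we may reorder the letters so that $y=y_1y'$ with
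$y_1\in\cM_v^\circ$, and then $xy=(xy_1)^\circ y'+\tau(xy_1)y'$. In
both cases, $xy$ is a sum of two orthogonal reduced products of
length at most $|g|+1$. Each has $2$-norm at most
$\|xy\|_2\leqslant\|y\|_2$. The lemma follows by induction on $\ell$.
\end{proof}

The last lemma of this section is a graph product version of a
standard fact about intertwiners; compare \cite[Theorem~1.1]{IPP08}
and \cite{CF17}.

\begin{lemma}\label{lem:intertwiner}
Let $\cM=\cM_\Gamma$, let $v,v'\in\Gamma$, and let
$\cD\subseteq p\cM_vp$ be a diffuse von Neumann subalgebra, where
$p\in\cM_v$ is a nonzero projection. Suppose that
$\varphi\colon\cD\to\cM_{v'}$ is a $^*$-homomorphism and that a
nonzero $a\in p\cM$ satisfies $xa=a\varphi(x)$ for all $x\in\cD$.
Then $v=v'$ and $a\in\cM_v\vt\cM_{\lk(v)}$. In particular,
\begin{equation}\label{eq:commutant}
 \cD'\cap p\cM p=(\cD'\cap p\cM_vp)\vt\cM_{\lk(v)}.
\end{equation}
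\end{lemma}

\begin{proof}
Grouping the summands in \eqref{eq:fock} according to the double
cosets $\langle v\rangle g\langle v'\rangle$ decomposes $L^2(\cM)$
into $\cM_v$-$\cM_{v'}$-bimodules. Choose $g$ of minimal length in
its double coset, and let $\mathbf g$ be a reduced word for $g$. The
words $(v,\mathbf g)$ and $(\mathbf g,v')$ are reduced. Hence
$(v,\mathbf g,v')$ is reduced unless $v=v'$ and all vertices of
$\mathbf g$ lie in $\lk(v)$. These exceptional double cosets occur
only for $v=v'$, and together they contribute
$L^2(\cM_v\vt\cM_{\lk(v)})$.

By \eqref{eq:fock}, every other double coset contributes the
bimodule
\[
 L^2(\cM_v)\otimes\cH_g\otimes L^2(\cM_{v'}).
\]
The component $\xi$ of $a$ in this bimodule satisfies $p\xi=\xi$ and
$x\xi=\xi\varphi(x)$ for $x\in\cD$. Let $(x_n)$ be a sequence of
unitary operators in $\cD$ tending weakly to zero. Approximating
$\xi$ by finite sums of elementary tensors, we obtain
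\[
 \|\xi\|^2=\langle x_n\xi,\xi\varphi(x_n)\rangle\longrightarrow0.
\]
Thus only the exceptional components of $a$ can be nonzero. To
obtain \eqref{eq:commutant}, take $\varphi$ to be the inclusion map.
\end{proof}

Suppose that $\Gamma$ is nonempty and every $\cM_v$ is a type
$\mathrm{II}_1$ factor. By \eqref{eq:commutant}, the center of
$\cM_\Gamma$ lies in $\bigcap_v\cM_{\lk(v)}$. This intersection
equals $\CC1$ by \eqref{eq:fock}, because $v\notin\lk(v)$. Hence
$\cM_\Gamma$ is a type $\mathrm{II}_1$ factor.

\section{Ultraproduct factors inside graph products}\label{sec:vertex}

This section is devoted to Theorem~\ref{thm:vertex}. Fix a graph
product $\cM=\cM_\Gamma$ over a nonempty graph and a nonzero
projection $p\in\cM$. For $\ell\geqslant1$, define a seminorm on
$\cM$ by
\[
 \nu_\ell(x)=\sup_y|\langle x,y\rangle|,
\]
where $y$ ranges over the reduced products of length at most $\ell$
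with $\|y\|_2\leqslant1$. We have $\nu_\ell\leqslant\nu_{\ell+1}$ and
$\nu_\ell(x^*)=\nu_\ell(x)$.

The important feature of the next lemma is that the bound in $(2)$
does not depend on $m$.

\begin{lemma}\label{lem:position}
Let $\cQ\subseteq p\cM p$ be a von Neumann subalgebra such that
$\cQ\not\prec_{\cM}\cM_v$ for every $v\in\Gamma$. Let
$\ell,m\geqslant1$, let $\eta>0$, and let $F\subseteq\cM$ be finite.
Then there are unitary operators $u_1,\ldots,u_m\in\cQ$ such that
\begin{enumerate}[label=$(\arabic*)$, leftmargin=*]
 \item $|\langle u_i,z\rangle|\leqslant\eta$ for all $i$ and all
 $z\in F\cup\{u_1,\ldots,u_{i-1}\}$;
 \item every reduced product $y$ of length at most $\ell$ satisfies
 \[
  \sum_{i=1}^m|\langle u_i,y\rangle|\leqslant(\ell^2+2)\|y\|_2.
 \]
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\delta=1/(m(\ell+2))$. Along with the $u_i$, we construct
finite sets $\emptyset=V_0\subseteq V_1\subseteq\cdots\subseteq V_m$
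of vertices and finite-dimensional subspaces
\[
 X_{0,v}\subseteq X_{1,v}\subseteq\cdots\subseteq X_{m,v}
 \subseteq\cM_v^\circ,
\]
with $X_{i,v}=0$ for $v\notin V_i$. Let $Y_i$ be the linear span of
the scalars and the reduced products whose letters all lie in the
spaces $X_{i,v}$. In addition to $(1)$, we require the following.
\begin{enumerate}[label=(\alph*), leftmargin=*]
 \item The $2$-norm distance from $u_i$ to $Y_i$ is at most $\delta$.
 \item If $y$ is a reduced product of length at most $\ell$ with all
 vertices in $V_{i-1}$, and at most one of its letters lies outside
 the spaces $X_{i-1,v}$, then
 $|\langle u_i,y\rangle|\leqslant\delta\|y\|_2$.
\end{enumerate}

Suppose that the first $i-1$ steps are complete. Fix orthonormal
bases of the spaces $X_{i-1,v}$, and put $n=1+\sum_v\dim X_{i-1,v}$.
Let $G$ be the finite set of all products of at most $\ell$ basis
vectors, including $1$. Consider $y$ as in (b), of positive length.
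Keep one letter $y_r\in\cM_v^\circ$ fixed, choosing the exceptional
letter if there is one, and expand the other letters in the bases.
This expresses $y$ as a sum of at most $n^\ell$ terms
$\lambda\,ay_rb$, where $a,b\in G$ and
$|\lambda|\,\|y_r\|_2\leqslant\|y\|_2$. Since
$\langle u,ay_rb\rangle=\langle E_{\cM_v}(a^*ub^*),y_r\rangle$, we
obtain
\[
 |\langle u,y\rangle|\leqslant n^\ell\,\|y\|_2
 \max_{v\in V_{i-1}}\max_{a,b\in G}\|E_{\cM_v}(a^*ub^*)\|_2
 \qquad(u\in\cM).
\]
Also, $|\langle u,z\rangle|\leqslant\|E_{\cM_v}(z^*u)\|_2$ for every
$z\in\cM$ and every vertex $v$. Lemma~\ref{lem:popa} therefore
provides a unitary $u_i\in\cQ$ satisfying $(1)$ and (b). Reduced
products span a dense subspace of $L^2(\cM)$, so we can then choose
$V_i$ and the $X_{i,v}$ to satisfy (a).

It remains to verify $(2)$. Let $y=y_1\cdots y_k$ be a reduced
product with $k\leqslant\ell$, and let $V$ be its set of vertices. We
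may assume that $y$ and all its letters have $2$-norm $1$. On each
$\cM_v^\circ$, let $P_i$ be the orthogonal projection onto $X_{i,v}$,
and put $\Delta_i=P_i-P_{i-1}$. By \eqref{eq:fock}, the operator
\[
 y^{(i)}=(P_iy_1)\cdots(P_iy_k)
\]
is the orthogonal projection of $y$ onto the closure of $Y_i$. Thus
(a) gives
\[
 |\langle u_i,y-y^{(i)}\rangle|\leqslant\delta.
\]
If $V\not\subseteq V_i$, then $y^{(i)}=0$. There is at most one index
$i$ with $V\subseteq V_i$ and $V\not\subseteq V_{i-1}$. For that
index we use $|\langle u_i,y\rangle|\leqslant1$.

Suppose now that $V\subseteq V_{i-1}$. Expand $y^{(i)}$ by writing
$P_i=P_{i-1}+\Delta_i$ in every position. There are $k+1$ terms in
which $\Delta_i$ occurs at most once. By (b), each has inner product
with $u_i$ of modulus at most $\delta$. Group the remaining terms
according to the first two positions $r<r'$ at which $\Delta_i$
occurs. The sum of one group is the reduced product obtained by
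applying $\Delta_i$ at $r$ and $r'$, $P_{i-1}$ at the other positions
before $r'$, and $P_i$ at the positions after $r'$. Its $2$-norm is
at most $\|\Delta_iy_r\|_2\|\Delta_iy_{r'}\|_2$.

Consequently, for all indices $i$ with at most one exception,
\[
 |\langle u_i,y\rangle|\leqslant(\ell+2)\delta
 +\sum_{r<r'}\|\Delta_iy_r\|_2\,\|\Delta_iy_{r'}\|_2.
\]
The projections $\Delta_1,\ldots,\Delta_m$ are mutually orthogonal,
so $\sum_i\|\Delta_iy_r\|_2^2\leqslant1$ for every $r$. By the
Cauchy--Schwarz inequality,
\[
 \sum_{i=1}^m|\langle u_i,y\rangle|
 \leqslant1+m(\ell+2)\delta+\binom{\ell}{2}\leqslant\ell^2+2.\qedhere
\]
\end{proof}

We now form random sums of these unitary operators and extract
symmetries from them.

\begin{proposition}\label{prop:rademacher}
Let $\cN\subseteq p\cM p$ be a type $\mathrm{II}_1$ factor such that
$\cN\not\prec_{\cM}\cM_v$ for every $v\in\Gamma$. Then there are a
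Rademacher sequence $(s_j)$ in $\cN$ and self-adjoint operators
$x_j\in\cN$ such that
\begin{equation}\label{eq:witness}
 \|x_j\|_2\leqslant2,\qquad\nu_j(x_j)\leqslant\frac1j,\qquad
 \tau(x_js_j)\geqslant\frac{\tau(p)}{128}\qquad(j\geqslant1).
\end{equation}
\end{proposition}

\begin{proof}
Write $\sigma=\tau(p)$. Suppose that $s_1,\ldots,s_{j-1}$ have been
chosen. Let $\cD\subseteq\cN$ be the algebra generated by these
operators and $p$, and let $e_1,\ldots,e_d$ be its minimal
projections. Set
\[
 \cQ=\cD'\cap\cN=\bigoplus_{k=1}^de_k\cN e_k.
\]
If $\cQ\prec_{\cM}\cM_v$, then cutting an intertwiner by a suitable
$e_k$ shows that $\cN\prec_{\cM}\cM_v$. Hence
Lemma~\ref{lem:position} applies to $\cQ$. We use it with $\ell=j$,
$F=\{e_1,\ldots,e_d\}$, and $m\geqslant j^2(j^2+2)^2$.

For signs $\varepsilon_1,\ldots,\varepsilon_m\in\{-1,1\}$, put
\[
 z=\frac1{\sqrt m}\sum_{i=1}^m\varepsilon_iu_i\in\cQ.
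\]
By Lemma~\ref{lem:position}$(2)$, we have $\nu_j(z)\leqslant1/j$. By
Lemma~\ref{lem:position}$(1)$,
\[
 \bigl|\|z\|_2^2-\sigma\bigr|\leqslant m\eta,\qquad
 \|E_{\cD}(z)\|_2^2=\sum_{k=1}^d\frac{|\tau(e_kz)|^2}{\tau(e_k)}
 \leqslant m\eta^2\sum_{k=1}^d\frac1{\tau(e_k)}.
\]
Taking $\eta$ sufficiently small, we thus have $\|z\|_2\leqslant2$ and
$\|z-E_{\cD}(z)\|_2^2\geqslant\sigma/2$ for every choice of signs.

When $\tau((z^*z)^2)$ is averaged over all signs, at most $3m^2$
terms survive, each of modulus at most $\sigma/m^2$. We can therefore
fix signs for which $\|z\|_4^4\leqslant3\sigma$. Choose $x_j$ to be
the real or the imaginary part of $z$, in such a way that
$h=x_j-E_{\cD}(x_j)$ satisfies $\|h\|_2^2\geqslant\sigma/4$. The first
two inequalities in \eqref{eq:witness} hold, and
$\|h\|_4\leqslant2(3\sigma)^{1/4}$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
 \|h\|_1\geqslant\frac{\|h\|_2^3}{\|h\|_4^2}
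 \geqslant\frac{\sigma}{32\sqrt3}\geqslant\frac{\sigma}{64}.
\end{equation}

Let $\mu_k$ be a median of the spectral distribution of $x_je_k$ in
the factor $e_k\cN e_k$. The spectral projections of $x_je_k$ for
$(\mu_k,\infty)$ and $(-\infty,\mu_k)$ both have trace at most
$\tau(e_k)/2$. By dividing the spectral projection for $\{\mu_k\}$
between them, we enlarge them to projections $e_k^+$ and $e_k^-$ of
equal trace with sum $e_k$. Put
\[
 s_j=\sum_{k=1}^d(e_k^+-e_k^-),\qquad\mu=\sum_{k=1}^d\mu_ke_k\in\cD.
\]
Then $s_j$ is a self-adjoint unitary in $\cN$ that commutes with
$\cD$ and satisfies $E_{\cD}(s_j)=0$. The induction therefore produces
a Rademacher sequence. Finally, $s_j(x_j-\mu)=|x_j-\mu|$ and
$h=(x_j-\mu)-E_{\cD}(x_j-\mu)$. By \eqref{eq:holder},
\[
 \tau(x_js_j)=\|x_j-\mu\|_1\geqslant\frac12\|h\|_1
 \geqslant\frac{\sigma}{128}.\qedhere
\]
\end{proof}

To prove Theorem~\ref{thm:vertex}, we show that such a Rademacher
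sequence cannot be conjugate to a sufficiently sparse subsequence of
itself.

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Suppose that $\cN\not\prec_{\cM}\cM_v$ for every $v\in\Gamma$, and
take $(s_j)$ and $(x_j)$ from Proposition~\ref{prop:rademacher}. Let
$\cA$ be the $^*$-algebra generated by the vertex algebras. For each
$j$, choose $y_j\in\cA$ with $\|s_j-y_j\|_2\leqslant1/j$, and choose
$d_j\geqslant1$ such that $y_j$ is a sum of at most $d_j$ monomials of
degree at most $d_j$. Fix integers $n_1<n_2<\cdots$ with
\[
 n_j\geqslant j\,d_j\,2^{d_j+2j}.
\]

Let $a$ and $b$ be any monomials of degree at most $j$. Since
$n_j\geqslant d_j+2j$, Lemma~\ref{lem:monomial} and
\eqref{eq:witness} give
\[
 |\tau(x_{n_j}ay_jb)|\leqslant d_j\,2^{d_j+2j}\,\nu_{n_j}(x_{n_j})
 \leqslant\frac1j.
\]
As $\|x_{n_j}\|_2\leqslant2$, it follows that
$|\tau(x_{n_j}as_jb)|\leqslant3/j$. Hence
\begin{equation}\label{eq:vanishing}
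 \lim_{j\to\infty}\tau(x_{n_j}as_jb)=0
\end{equation}
for all $a,b\in\cA$. For contractions $a,a',b,b'\in\cM$, we have
\[
 |\tau(x_{n_j}as_jb)-\tau(x_{n_j}a's_jb')|
 \leqslant2\|a-a'\|_2+2\|b-b'\|_2.
\]
By Kaplansky's density theorem, \eqref{eq:vanishing} holds for all
$a,b\in\cM$.

The subsequence $(s_{n_j})$ is again a Rademacher sequence in $\cN$.
By Lemma~\ref{lem:conjugacy}, there is a unitary $u\in\cN$ with
$us_ju^*=s_{n_j}$ for every $j$. Then
\[
 \tau(x_{n_j}us_ju^*)=\tau(x_{n_j}s_{n_j})
 \geqslant\frac{\tau(p)}{128}\qquad(j\geqslant1),
\]
which contradicts \eqref{eq:vanishing}.
\end{proof}

\begin{remark}\label{rem:prime}
Theorem~\ref{thm:vertex} contains the primeness of ultraproduct
factors, which we need below. Indeed, let $\cN=\cQ_1\vt\cQ_2$ with
both $\cQ_i$ of type $\mathrm{II}_1$. A weakly null sequence of
unitary operators in $\cQ_2$ shows, by Lemma~\ref{lem:popa}, that
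$\cN\not\prec_{\cN}\cQ_1$. Likewise $\cN\not\prec_{\cN}\cQ_2$. Hence
$\cN$ is not an ultraproduct factor.
\end{remark}

\section{Unique decomposition for products of ultraproduct factors}
\label{sec:rigidity}

We turn to Theorem~\ref{thm:rigidity} and its applications. The
passage from intertwining to conjugacy follows the general pattern
of \cite{OP04,Oz06}. We use $\theta$ to identify the type
$\mathrm{II}_1$ factors $\cN_\Gamma$ and $\cP_\Lambda$, and denote
both by $\cM$. For $v\in\Gamma$ and $w\in\Lambda$, write
\[
 \cL_v=\cN_{\lk(v)},\qquad\cK_w=\cP_{\lk(w)}.
\]
Each of these algebras is either $\CC1$ or a type $\mathrm{II}_1$
factor.

We say that $v$ and $w$ are \emph{matched} if there are a nonzero
partial isometry $a\in\cM$ and projections $p\in\cN_v$, $e\in\cL_v$,
$q\in\cP_w$, $f\in\cK_w$ such that
\begin{equation}\label{eq:matched}
 aa^*=pe,\qquad a^*a=qf,\qquad a(q\cP_wq)a^*=(p\cN_vp)e.
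\end{equation}
This condition is symmetric in the two graph product decompositions.
Taking relative commutants and using \eqref{eq:commutant}, we also
obtain $a(qf\cK_wf)a^*=pe\cL_ve$. Thus there are $^*$-isomorphisms
$\rho\colon p\cN_vp\to q\cP_wq$ and $\chi\colon e\cL_ve\to f\cK_wf$
such that
\begin{equation}\label{eq:rhochi}
 xa=a\rho(x)\quad(x\in p\cN_vp),\qquad
 ya=a\chi(y)\quad(y\in e\cL_ve).
\end{equation}

We shall use the splitting theorem of Ge and Kadison \cite{GK96}: if
$\cN$ is a factor and $\cL$ is a von Neumann algebra, then every von
Neumann algebra between $\cN\otimes1$ and $\cN\vt\cL$ equals
$\cN\vt\cC$ for a von Neumann subalgebra $\cC\subseteq\cL$.

\begin{proposition}\label{prop:matched}
If $\cN_v\prec_{\cM}\cP_w$, then $v$ and $w$ are matched.
\end{proposition}

\begin{proof}
We first obtain \eqref{eq:matched} with an inclusion in place of the
last equality. Choose projections $p_0\in\cN_v$ and $q_0\in\cP_w$, a
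unital normal $^*$-homomorphism
$\varphi\colon p_0\cN_vp_0\to q_0\cP_wq_0$, and a nonzero partial
isometry $a_0\in p_0\cM q_0$ with $xa_0=a_0\varphi(x)$ for
$x\in p_0\cN_vp_0$. The range $\cD$ of $\varphi$ is a type
$\mathrm{II}_1$ factor. Put $\cB=\cD'\cap q_0\cP_wq_0$. By
\eqref{eq:commutant}, we have $a_0a_0^*=p_0e_0$ for a projection
$e_0\in\cL_v$, and
\[
 a_0^*a_0\in\cD'\cap q_0\cM q_0=\cB\vt\cK_w.
\]
Conjugation by $a_0^*$ identifies the relative commutants
$p_0e_0\cL_ve_0$ and $a_0^*a_0(\cB\vt\cK_w)a_0^*a_0$, so the latter
is a factor. Since $\cK_w$ is a factor, the central support of
$a_0^*a_0$ in $\cB\vt\cK_w$ is a central projection $z$ of $\cB$. It
follows that $\cB z\vt\cK_w$ is a factor.

There are nonzero projections $q_1\in\cB z$ and $f_1\in\cK_w$ such
that $q_1f_1$ is equivalent in this factor to a subprojection of
$a_0^*a_0$. Indeed, if $\cB z$ and $\cK_w$ are both
finite-dimensional, we take minimal projections. Otherwise, we can
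make $\tau(q_1f_1)$ arbitrarily small. Choose $c\in\cB\vt\cK_w$ with
$c^*c=q_1f_1$ and $cc^*\leqslant a_0^*a_0$, and set $a_1=a_0c$. Then
\[
 a_1^*a_1=q_1f_1,\qquad xa_1=a_1\varphi(x)q_1\quad(x\in p_0\cN_vp_0).
\]
As before, $a_1a_1^*=p_0e_1$ for a projection $e_1\in\cL_v$. Since
$a_1^*a_1$ commutes with $q_1\cP_wq_1$, the algebra
\[
 \cQ=a_1(q_1\cP_wq_1)a_1^*
\]
is isomorphic to $q_1\cP_wq_1$. Thus $\cQ$ is an ultraproduct factor
with unit $p_0e_1$, and it contains $(p_0\cN_vp_0)e_1$.

Next we apply Theorem~\ref{thm:vertex} to $\cQ$ inside $\cN_\Gamma$.
This gives a vertex $v'\in\Gamma$, a projection $r\in\cQ$, a
$^*$-homomorphism $\psi\colon r\cQ r\to\cN_{v'}$, and a nonzero
partial isometry $b\in r\cM$ with $yb=b\psi(y)$ for $y\in r\cQ r$.
After conjugating by a unitary in $\cQ$, we may assume that $r=pe_1$
for a projection $p\leqslant p_0$ in $\cN_v$. Then $xb=b\psi(xe_1)$
for $x\in p\cN_vp$. By Lemma~\ref{lem:intertwiner}, $v'=v$ and
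$b\in\cN_v\vt\cL_v$.

The projection $bb^*$ commutes with $r\cQ r$, and hence with
$p\cN_vp$. Therefore $bb^*=pe_2$ for a projection $e_2\leqslant e_1$
in $\cL_v$, and
\[
 (p\cN_vp)e_2\subseteq(r\cQ r)bb^*=b\,\psi(r\cQ r)\,b^*
 \subseteq p\cN_vp\vt e_2\cL_ve_2.
\]
By the splitting theorem, $(r\cQ r)bb^*=p\cN_vp\vt\cC$ for some
$\cC\subseteq e_2\cL_ve_2$. The left-hand side is isomorphic to the
ultraproduct factor $r\cQ r$. By Remark~\ref{rem:prime}, $\cC$ is a
matrix algebra.

Let $e$ be a minimal projection of $\cC$, and let $r'\in r\cQ r$ be
the projection with $r'bb^*=pe$. Then
\begin{equation}\label{eq:equal-corners}
 (r'\cQ r')bb^*=(p\cN_vp)e.
\end{equation}
Write $r=a_1q_2a_1^*$ and $r'=a_1qa_1^*$, where
$q\leqslant q_2\leqslant q_1$ are projections in $\cP_w$. By
\eqref{eq:commutant}, the relative commutant of $r\cQ r$ in $r\cM r$
is $a_1(q_2f_1\cK_wf_1)a_1^*$. Hence $bb^*=a_1q_2fa_1^*$ for a
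projection $f\leqslant f_1$ in $\cK_w$. The partial isometry
$a=a_1qf$ satisfies $a^*a=qf$ and $aa^*=r'bb^*=pe$. Together with
\eqref{eq:equal-corners}, this gives \eqref{eq:matched}.
\end{proof}

\begin{lemma}\label{lem:unique}
Each $v\in\Gamma$ is matched with exactly one $w\in\Lambda$.
\end{lemma}

\begin{proof}
Existence follows from Theorem~\ref{thm:vertex} and
Proposition~\ref{prop:matched}. Suppose that $v$ is matched with $w$
through $a,p,e,\rho$, and with $w'$ through $a',p',e',\rho'$, as in
\eqref{eq:matched} and \eqref{eq:rhochi}. Since $\cN_v$ and $\cL_v$
are factors, there are nonzero partial isometries $c\in p\cN_vp'$ and
$d\in e\cL_ve'$. Put $b=a^*cda'$. Then $aba'^*=cd\ne0$, so $b\ne0$.
Moreover, $\rho(cc^*)b=b$, and for $x\in cc^*\cN_vcc^*$ we have
\[
 \rho(x)b=a^*xcda'=a^*cd(c^*xc)a'=b\,\rho'(c^*xc).
\]
Thus $b$ intertwines a corner of $\cP_w$ into $\cP_{w'}$.
Lemma~\ref{lem:intertwiner} yields $w=w'$.
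\end{proof}

We can now recover the graph and the vertex algebras.

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Let $\alpha(v)$ be the vertex matched with $v$. Lemma~\ref{lem:unique}
also holds with the two decompositions interchanged, so $\alpha$ is a
bijection. Fix $v\in\Gamma$, put $w=\alpha(v)$, and take the data in
\eqref{eq:matched} and \eqref{eq:rhochi}.

We first show that $\alpha$ preserves adjacency. Let $v'\in\lk(v)$.
Then $\cN_{v'}\subseteq\cL_v$ is an inclusion of type $\mathrm{II}_1$
factors. After multiplying $a$ on the left by a unitary in $\cL_v$,
we may assume that $e\in\cN_{v'}$. The algebra
$\chi(e\cN_{v'}e)\subseteq f\cK_wf$ is an ultraproduct factor, and in
particular $\lk(w)\ne\emptyset$. Apply Theorem~\ref{thm:vertex}
inside the graph product $\cK_w$. We obtain $w'\in\lk(w)$, a
projection $e_0\in e\cN_{v'}e$, a normal $^*$-homomorphism
$\psi\colon e_0\cN_{v'}e_0\to\cP_{w'}$, and a nonzero partial
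isometry $c\in\chi(e_0)\cK_w\psi(e_0)$ such that $\chi(x)c=c\psi(x)$
for $x\in e_0\cN_{v'}e_0$. Then $e_0ac=ac$ and
\[
 (ac)^*(ac)=qc^*c\ne0,\qquad
 x(ac)=(ac)\psi(x)\quad(x\in e_0\cN_{v'}e_0).
\]
Hence $\cN_{v'}\prec_{\cM}\cP_{w'}$. By
Proposition~\ref{prop:matched}, $\alpha(v')=w'\in\lk(w)$. The same
argument applies to $\alpha^{-1}$, so $\alpha$ is a graph
isomorphism.

$(1)$ If $v$ is isolated, then so is $w$, and $e=f=1$. After cutting
$a$ by a subprojection of $p$ in $\cN_v$, we may assume that
$\tau(p)=\tau(q)=1/k$ for an integer $k$. Choose partial isometries
$c_1,\ldots,c_k\in\cN_v$ and $d_1,\ldots,d_k\in\cP_w$ with
\[
 c_i^*c_i=p,\qquad d_i^*d_i=q,\qquad
 \sum_{i=1}^kc_ic_i^*=\sum_{i=1}^kd_id_i^*=1.
\]
Then $u=\sum_id_ia^*c_i^*$ is unitary, and
$uxu^*=\sum_{i,j}d_i\rho(c_i^*xc_j)d_j^*$ for $x\in\cN_v$. Therefore
$u\cN_vu^*=\cP_w$.

$(2)$ If $v$ is not isolated, then $\cL_v$ and $\cK_w$ are type
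$\mathrm{II}_1$ factors. Put $t_v=\tau(q)/\tau(p)$. The isomorphism
$\rho$ gives $\cN_v\cong(\cP_w)^{t_v}$. Since
$\tau(p)\tau(e)=\tau(aa^*)=\tau(q)\tau(f)$, we have
$\tau(f)/\tau(e)=1/t_v$. The isomorphism $\chi$ then gives
$\cL_v\cong(\cK_w)^{1/t_v}$.
\end{proof}

For graphs without edges, we obtain the solution of
\cite[Problem~50]{KE25}.

\begin{corollary}\label{cor:free}
Let $(\cN_i)_{i\in I}$ and $(\cP_j)_{j\in J}$ be nonempty families of
type $\mathrm{II}_1$ factors, and let $\omega$ be a free ultrafilter
on $\NN$. Then
\[
 \ast_{i\in I}\,\cN_i^\omega\cong\ast_{j\in J}\,\cP_j^\omega
\]
if and only if there is a bijection $\alpha\colon I\to J$ such that
$\cN_i^\omega\cong\cP_{\alpha(i)}^\omega$ for every $i\in I$. In that
case, $\cN_i$ is elementarily equivalent to $\cP_{\alpha(i)}$ for
every $i$.
\end{corollary}

\begin{proof}
Necessity is Theorem~\ref{thm:rigidity}$(1)$. For sufficiency, take
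the free product of the given isomorphisms.
\end{proof}

For finite complete graphs, we obtain the classification that settles
\cite[Problem~49]{KE25}.

\begin{corollary}\label{cor:tensor}
Let $\cN_1,\ldots,\cN_k$ and $\cP_1,\ldots,\cP_l$ be type
$\mathrm{II}_1$ factors, and let $\omega$ be a free ultrafilter on
$\NN$. Then
\[
 \cN_1^\omega\vt\cdots\vt\cN_k^\omega\cong
 \cP_1^\omega\vt\cdots\vt\cP_l^\omega
\]
if and only if $k=l$ and there are a permutation $\alpha$ and numbers
$t_1,\ldots,t_k>0$ such that
\[
 t_1\cdots t_k=1,\qquad
 \cN_i^\omega\cong\bigl(\cP_{\alpha(i)}^{\,t_i}\bigr)^\omega
 \quad(1\leqslant i\leqslant k).
\]
In that case, $\cN_i$ is elementarily equivalent to
$\cP_{\alpha(i)}^{\,t_i}$ for every $i$.
\end{corollary}

\begin{proof}
Sufficiency follows from $(\cP^t)^\omega\cong(\cP^\omega)^t$ and
$\cP^s\vt\cQ^t\cong(\cP\vt\cQ)^{st}$.

For necessity, Theorem~\ref{thm:rigidity} gives $k=l$. We argue by
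induction on $k$, the case $k=1$ being clear. Let $k\geqslant2$. By
Theorem~\ref{thm:rigidity}$(2)$, after renumbering the $\cP_j$ there
is $t_1>0$ such that $\cN_1^\omega\cong(\cP_1^{t_1})^\omega$ and
\[
 \cN_2^\omega\vt\cdots\vt\cN_k^\omega\cong
 \bigl(\cP_2^{1/t_1}\bigr)^\omega\vt\cP_3^\omega\vt\cdots\vt\cP_k^\omega.
\]
Apply the induction hypothesis to this isomorphism, and absorb
$1/t_1$ into the amplification of $\cP_2$. This gives the remaining
numbers $t_2,\ldots,t_k$, whose product is $1/t_1$.
\end{proof}

\begin{remark}\label{rem:amplification}
The amplifications in Corollary~\ref{cor:tensor} are necessary even
at the level of elementary equivalence. Ando and Goldbring
\cite{AG26} proved that a matrix ultraproduct
$\cQ=\prod_\omega M_n(\CC)$ is elementarily equivalent to $\cQ^t$ only
for $t=1$. By the downward L\"owenheim--Skolem theorem \cite{FHS14},
there is a separable type $\mathrm{II}_1$ factor $\cN$ elementarily
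equivalent to $\cQ$. Then $M_2(\cN)$ is elementarily equivalent to
$M_2(\cQ)$, and hence not to $\cN$. Nevertheless,
\[
 M_2(\cN)^\omega\vt(\cN^{1/2})^\omega\cong\cN^\omega\vt\cN^\omega.
\]
Thus \cite[Problem~49]{KE25}, read without amplifications, has a
negative answer. Corollary~\ref{cor:tensor} shows that moving an
amplification from one tensor factor to the other is the only way in
which uniqueness can fail.
\end{remark}

\end{document}
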